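\documentclass[reqno]{amsart}
\usepackage{amsfonts, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section} \numberwithin{theorem}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\p}{\partial}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
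\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Vir}{Vir}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Primitive ideals for Lie superalgebras of vector fields]
{Primitive ideals for Lie superalgebras of vector fields of types $W$ and $K$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Duflo's theorem for Lie superalgebras of vector
fields: every non-zero primitive ideal is the annihilator of a finite tensor
product of irreducible smooth modules, and it determines the annihilators of
the factors. In particular, we find all primitive ideals for the Witt and
Virasoro algebras.
\end{abstract}

\maketitle

\section{Introduction}

A finite simple Lie conformal superalgebra of Virasoro type gives rise to two
Lie superalgebras of vector fields. One is its annihilation algebra, with
polynomial coefficients. The other is a superconformal algebra, with Laurent
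coefficients. The smallest examples are $\Der\CC[t]$ and the Witt algebra
$\Der\CC[t,t^{-1}]$. For the classification of these objects see
\cite{FK,KL,CLY}.

The finite irreducible conformal modules are now known. They were found in
\cite{CK,CL} for small numbers of odd variables, in \cite{BKLR} for types $W$
and $S$, in \cite{BKL1} for $K_n$, in \cite{BKL2,MZ} for $CK_6$, and in
\cite{BC} for $K'_4$. As in Rudakov's work \cite{R}, they are quotients of
modules induced from the stabilizer of a point. Irreducible cuspidal modules
were classified in \cite{BF,MMZ}, among other papers. All these results
impose a finiteness condition on the module.

Without such a condition, the standard problem is to classify irreducible
modules up to their annihilators, which are the \emph{primitive ideals} of the
enveloping algebra. For finite-dimensional solvable Lie algebras this is done
by the orbit method \cite{D}. For semisimple ones, Duflo \cite{Du} proved that
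highest weight modules already produce all primitive ideals.

For vector fields the problem has been studied mainly in the case of the Witt
algebra. Conley and Martin \cite{CM} computed the annihilators of tensor
densities. Iyudu and Sierra \cite{IS} showed that all proper quotients of the
enveloping algebra have polynomial growth. Petukhov and Sierra \cite{PS}
classified the Poisson primitive ideals of the symmetric algebra. Pham
\cite{Ph} attached to each of those a primitive ideal, using homomorphisms to
tensor products of Weyl algebras and enveloping algebras of solvable Lie
algebras. As far as we know, it has remained open whether there are other
primitive ideals, and there is no classification for superalgebras or for
several variables.

In the present paper we treat the algebras $W(r,n)$ with $r\geq1$,
$K(2l+1,n)$ with $n\neq 2l+4$, $S(1,n)'$ and $E(1,6)$, with polynomial or
Laurent coefficients. Let $L$ be one of them. An $L$-module is \emph{smooth at
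a point $x$} if each vector is killed by the fields vanishing to sufficiently
high order at $x$. Conformal modules are of this kind. Our main result
(Theorem~\ref{th:main}) says that \emph{the non-zero primitive ideals of
$U(L)$ are exactly the ideals
\[
\Ann\big(Z_1(x_1)\ot\cdots\ot Z_k(x_k)\big),\qquad k\geq 0,
\]
where the $Z_i(x_i)$ are non-trivial irreducible modules, smooth at distinct
points $x_i$. Such an ideal does not depend on the points, and it determines
$k$ and the annihilators of the factors up to order.} So smooth modules play
the role that highest weight modules play in Duflo's theorem. The annihilators
of the factors are obtained by induction from primitive ideals of
finite-dimensional Lie superalgebras (Theorem~\ref{th:one}).

For the Witt algebra the answer is an explicit bijection
(Theorem~\ref{th:witt}). We also prove that the enveloping algebra of the
Virasoro algebra becomes simple at every non-zero central charge, and that the
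same holds for its superconformal extensions of the above types
(Theorem~\ref{th:central}).

The proof has three parts. First, we show that every non-faithful module
satisfies a locality identity involving a finite number $k$ of points
(Theorem~\ref{th:identity}). Second, we use this identity to embed every
non-trivial non-faithful irreducible module in a $\cD$-module on the
configuration space of $k$ points (Theorem~\ref{th:embed}). Third, we take a
fibre of an associated bimodule and extract irreducible smooth modules from it
(Sections~\ref{sec:bimod} and~\ref{sec:prim}). Two technical lemmas are proved
in the appendices.

For $k=1$ our identities are a form of the differentiators of Billig and
Futorny \cite{BF}, and the construction of Section~\ref{sec:conf} is a dual,
many-point version of their cover. Lemma~\ref{lem:AV} is known for type $W$
\cite{BIN,XL}. The treatment of torsion in Section~\ref{sec:bimod} adapts an
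argument from \cite{BDK}.

We do not treat $K(2l+1,2l+4)$, the twisted superconformal algebras, or the
other simple Lie superalgebras of vector fields, such as the Hamiltonian ones.

\section{Lie superalgebras of vector fields and smooth modules}\label{sec:prelim}

We work over $\CC$. Modules and ideals are $\ZZ/2\ZZ$-graded, and the words
irreducible, prime and primitive are used in the graded sense. Signs dictated
by the sign rule are suppressed. All irreducible modules below have countable
dimension, so their even endomorphisms are scalars (Dixmier's lemma).

Let $\g$ be one of the following simple Lie superalgebras of polynomial vector
fields on $\CC^{r|n}$ (see \cite{K}):
\begin{equation}\label{eq:list}
\begin{gathered}
W(r,n)_+\quad (r\geq1),\qquad K(2l+1,n)_+\quad (r=2l+1,\ n\neq 2l+4),\\
S(1,n)'_+\quad (r=1,\ n\geq2),\qquad E(1,6)\quad (r=1,\ n=6).
\end{gathered}
\end{equation}
For $r=1$ these are the annihilation algebras of $W_n$, $K_n$ $(n\neq4)$,
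$S_n$ and $CK_6$ \cite{FK}. Let $\g=\bigoplus_j\g_j$ be the principal
gradation, let $\hat\g=\prod_j\g_j$, and put
\[
\n=\g_{<0},\qquad U_m=U(\g_{\geq0}/\g_{\geq m}).
\]
The subalgebra $\n$ is abelian or Heisenberg. Its supergroup acts simply
transitively on $\CC^{r|n}$, and we call its elements translations.

We have $\g=\CC[t_1,\dots,t_r]\ot E$ with $E$ finite-dimensional. This is
given by the coefficients of a vector field for type $W$, by generating
functions for type $K$, and by a $\CC[\p]$-basis of the conformal superalgebra
in the last two cases. In these coordinates the bracket is a bidifferential
operator, and the inclusion into vector fields is a differential operator. The
even part $\n_{\bar0}$ acts on the first factor only, so the graded dual
$\g^\#$ is a free $U(\n_{\bar0})$-module.

Fix a non-empty principal open set $X\subset\CC^r$, for example $\CC^r$ or
$(\CC^\times)^r$, and put
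\[
\cO=\CC[X]\ot\Lambda(n),\qquad L=\CC[X]\ot E\subset\Der\cO,\qquad U=U(L).
\]
We denote by $\delta:U\to U^{\ot k}$ the iterated coproduct. An
\emph{$(\cO,L)$-module} is a module over both $\cO$ and $L$ in which
$[u,f]=u(f)$. The next lemma is proved in Appendix~A.

\begin{lemma}\label{lem:basic}
(a) There are finitely many differential operators $D_j:L\to L$ and elements
$v_j\in L$ such that
\begin{equation}\label{eq:perfect}
u=\sum_j\,[D_ju,v_j]\qquad\text{for all }u\in L.
\end{equation}

(b) $L$ is simple.

(c) There are an $(\cO,L)$-module $V$, finitely generated and torsion-free
over $\CC[X]$, and a morphism of $L$-modules $\pi:V\to L$ which is a
differential operator and has a $\CC[X]$-linear right inverse.
\end{lemma}

A $\g$-module is \emph{smooth} if each vector is killed by some $\g_{\geq m}$.
Every finitely generated smooth module over $\g$, or over a direct sum of
copies of $\g$, is Noetherian. Indeed, for $m$ large its associated graded
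module under the PBW filtration is finitely generated over the symmetric
algebra of $\g/\g_{\geq m}$, or of the corresponding direct sum.

For $x\in X$, expand a field at $x$ and translate $x$ to the origin. This
gives a homomorphism $\tau_x:L\to\hat\g$. Through it a smooth module $Z$
becomes an $L$-module $Z(x)$. For distinct points $x_1,\dots,x_k$ the image of
$L$ in $\hat\g^{\oplus k}$ is dense. Hence $L$ and $\g^{\oplus k}$ have the
same submodules in a smooth $\g^{\oplus k}$-module.

The ideal $\Ann_UZ(x)$ does not depend on $x$. Indeed, for $a\in U$ and
$z\in Z$, the vector $\tau_x(a)z$ is a regular function of $x$. Its derivative
along $y\in\n_{\bar0}$ is $\tau_x([y,a])z$. So if an ideal kills $Z(x)$ for
one $x$, these functions vanish there with all their derivatives. We write
$J(Z)=\Ann_UZ(x)$, and more generally
\begin{equation}\label{eq:J}
J(Z_1,\dots,Z_k)=\Ann_U\big(Z_1(x_1)\ot\cdots\ot Z_k(x_k)\big)
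=\delta^{-1}\Big(\sum_iJ(Z_i)^{(i)}\Big).
\end{equation}
Here $P^{(i)}$ is the ideal of $U^{\ot k}$ generated by $P$ in the $i$-th
factor.

We shall use the Dixmier--Moeglin equivalence \cite{D,Mo}, in Letzter's
extension to finite-dimensional Lie superalgebras \cite{Le}.

\begin{theorem}\label{th:DM}
Let $\fp$ be a prime ideal of $U_m$, and let $Q_\fp$ be the Goldie quotient
ring of $U_m/\fp$. The following are equivalent:
\begin{enumerate}
\item $\fp$ is primitive;
\item all even central elements of $Q_\fp$ are scalars;
\item there is an ideal $\fp^+\supsetneq\fp$ such that every ideal strictly
containing $\fp$ contains a power of $\fp^+$.
\end{enumerate}
\end{theorem}

The result in \cite{Le} concerns ungraded ideals. The graded form follows,
since a graded prime is the intersection of an ungraded prime with its image
under the parity automorphism. The ring $Q_\fp$ is semisimple Artinian.

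We also need a standard fact about tensor products.

\begin{lemma}\label{lem:pure}
Let $A_1,\dots,A_k$ be primitive quotients of $U$. Every non-zero ideal of
$A_1\ot\cdots\ot A_k$ contains a non-zero product $a_1\ot\cdots\ot a_k$ of
homogeneous elements.
\end{lemma}

\begin{proof}
Take a non-zero element $\sum_{j=1}^sb_j\ot c_j$ of the ideal, with
$b_j\in A_1$ and $c_j\in A_2\ot\cdots\ot A_k$ homogeneous and $s$ minimal.
Suppose $s>1$. By minimality, $b_1\mapsto b_2$ extends to a bimodule map
$f:A_1b_1A_1\to A_1$. On a faithful irreducible $A_1$-module, $f$ defines an
endomorphism $\theta(bz)=f(b)z$.

If $\theta$ is even, it is a scalar, and then $b_2\in\CC b_1$. If $\theta$ is
odd, it supercommutes with both $b_1$ and $b_2=\theta b_1$. This gives
$\theta^2b_1=0$, so $\theta=0$ and $b_2=0$. Both cases contradict minimality.
Hence $s=1$, and we conclude by induction on $k$.
\end{proof}

\section{Identities in non-faithful modules}\label{sec:identity}

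Let $\omega:L^{\ot k}\to U$ be the multiplication map. The space $L^{\ot k}$
is a free $\CC[X^k]$-module. Let $\fd_{ab}\subset\CC[X^k]$ be the ideal of the
diagonal $x_a=x_b$. For a linear form $\ell$ on $\CC^r$, put
\[
\fd_k=\prod_{a<b}\fd_{ab},\qquad
\Delta_\ell=\prod_{a<b}\big(\ell(x_a)-\ell(x_b)\big)\in\fd_k .
\]
By the Nullstellensatz, an ideal containing a power of each $\Delta_\ell$
contains a power of $\fd_k$.

We shall often use that a differential operator lowers the order of vanishing
along a subvariety by a bounded amount. In particular, the bracket kills
$\fd_{12}^NL^{\ot2}$ for large $N$. Consequently, for large $N$, the
restriction of $\omega$ to $\fd_k^NL^{\ot k}$ is invariant under the symmetric
group $\mathfrak S_k$.

\begin{definition}
An $L$-module has \emph{index at most $k$} if it is killed by
$\omega(\fd_{k+1}^NL^{\ot(k+1)})$ for some $N$.
\end{definition}

The index of a module depends only on its annihilator. Index $0$ means that
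$L$ acts trivially.

\begin{lemma}\label{lem:index}
(a) A module generated by a vector killed by
$\omega(\fd_{k+1}^NL^{\ot(k+1)})$ has index at most $k$.

(b) The adjoint module has index at most $1$. So does $Z(x)$, for every cyclic
smooth module $Z$.
\end{lemma}

\begin{proof}
(a) Let $\mathfrak D\subset\cO^{\ot(k+1)}$ be the product of the ideals of the
diagonals, odd variables included. It is $L$-stable, it contains $\fd_{k+1}$,
and it has the same radical as the ideal generated by $\fd_{k+1}$. By
Lemma~\ref{lem:basic}(c), each member of either of the chains
\[
\omega(\fd_{k+1}^NL^{\ot(k+1)}),\qquad
\omega\pi^{\ot(k+1)}(\mathfrak D^NV^{\ot(k+1)}),\qquad N\geq1,
\]
contains a member of the other. The members of the second chain are
$\ad L$-stable, so their kernels in any module are submodules.

(b) The first claim holds because the bracket is bidifferential. For the
second, note that $\fd_2^{2N}L^{\ot2}$ is spanned by elements $u\ot u'$ in
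which $u$ or $u'$ vanishes to order $N$ at $x$. For large $N$, that factor and
$[u,u']$ kill the generator, and hence so does $uu'$. Now apply (a).
\end{proof}

The following lemma allows us to act separately on the factors of a tensor
product. It is proved in Appendix~B. We regard $L^{\ot k}$ as a subspace of
the algebra $U^{\ot k}$, on which $\mathfrak S_k$ acts by permutations.

\begin{lemma}\label{lem:sep}
Fix $\ell$, an element $c\in U^{\ot k}$, and a finite family of modules of
index at most $1$. There is $N$ with the following property. For each
$F\in\Delta_\ell^NL^{\ot k}$ there is $b\in U$ which acts as
$\sum_{\sigma\in\mathfrak S_k}\sigma(Fc)$ on every tensor product of $k$
modules from the family, and as zero on every tensor product of fewer than $k$
of them.
\end{lemma}

\begin{theorem}\label{th:identity}
Every non-zero ideal $J$ of $U$ contains $\omega(\fd_k^NL^{\ot k})$ for some
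$k$ and $N$. Thus every non-faithful $L$-module has finite index.
\end{theorem}

\begin{proof}
Write a non-zero $a\in J$ as $\sum_{j\leq k}\omega(s_j)$, where the
$s_j\in L^{\ot j}$ are symmetric and $s_k\neq0$. We may assume $k\geq1$.

The adjoint module is irreducible. It has no non-zero odd endomorphism
$\theta$: computing $[\theta u,\theta v]$ in two ways gives $\theta^2=0$. By
the density theorem, $L^{\ot k}$ is an irreducible $U^{\ot k}$-module. So for
any $v\in L^{\ot k}$ there is $c\in U^{\ot k}$ with $c\cdot s_k=v$.

Apply Lemma~\ref{lem:sep} to $c$ and the adjoint module, and let the resulting
$b$ act on $a$ by the adjoint action. The terms $s_j$ with $j<k$ are killed,
and we obtain
\begin{equation}\label{eq:inJ}
\omega\Big(\sum_\sigma\sigma(F\cdot v)\Big)\in J\qquad
\text{for all }F\in\Delta_\ell^NL^{\ot k},
\end{equation}
where $N$ depends on $v$ and $\ell$. By \eqref{eq:perfect}, every
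$y\in L^{\ot k}$ satisfies
\begin{equation}\label{eq:split}
y=\sum_{j_1,\dots,j_k}\big((D_{j_1}\ot\cdots\ot D_{j_k})y\big)\cdot
(v_{j_1}\ot\cdots\ot v_{j_k}).
\end{equation}
Only finitely many tensors $v$ occur here. So if $y$ is divisible by a
sufficiently high power of $\Delta_\ell$, then \eqref{eq:inJ} applies to each
term and gives $k!\,\omega(y)=\omega(\sum_\sigma\sigma y)\in J$. This holds
for every $\ell$, which proves the theorem.
\end{proof}

\section{Modules on configuration spaces}\label{sec:conf}

Let $\cD$ be the algebra of differential operators on $\cO$, and put
$T=\cD\ot U_m$. The space $\cO\ot L$ acts on every $(\cO,L)$-module by
$f\ot u\mapsto fu$. We call the module \emph{differentiable} if
$\fd_{12}^N(\cO\ot L)$ acts by zero for some $N$.

\begin{lemma}\label{lem:AV}
For each $m$ there is a homomorphism $\psi:U\to T$ with the following
properties.

(a) The restriction of $\psi$ to $L$ is a differential operator with values in
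$\Der\cO\oplus(\cO\ot\g_{\geq0}/\g_{\geq m})$, and the first component of
$\psi(u)$ is $u$. If $\tau_x(u)\in\hat\g_{\geq0}$, the second component has
value $\tau_x(u)$ at $x$.

(b) $T$ is generated by $\cO$ and $\psi(L)$.

(c) Every differentiable $(\cO,L)$-module is a $T$-module for large $m$, with
$L$ acting through $\psi$.
\end{lemma}

\begin{proof}
The commutator of the operators $fu$ makes $\cO\ot L$ a Lie superalgebra,
\begin{equation}\label{eq:algebroid}
[fu,gv]=fg[u,v]+fu(g)v-gv(f)u,
\end{equation}
which acts on $\cO$ by derivations.

Translate the Taylor expansion at a variable point, with even and odd
coordinates, to the origin. This gives a map $\tau:L\to\cO\hat\ot\g$. Its
$\cO$-linear extension identifies $\cO\hat\ot\g$ with the $\fd_{12}$-adic
completion of $\cO\ot L$. The elements acting by zero on $\cO$ form
$\cO\hat\ot\g_{\geq0}$. On them, \eqref{eq:algebroid} is the $\cO$-bilinear
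extension of the bracket of $\g_{\geq0}$. A complement is the subalgebra
$\cO\ot\n\simeq\Der\cO$ of $\cO\ot L$.

For $y\in\n$ we have $\tau([y,u])=y(\tau(u))$. Hence $[y,f\ot e]=y(f)\ot e$
for $e\in\g_{\geq0}$. So the completion is the semidirect sum
$\Der\cO\ltimes(\cO\hat\ot\g_{\geq0})$, and it maps to $T$. Let $\psi$ be the
restriction of this map to $L$. Then (a) is clear, and (b) holds since
$\cO\ot L$ is dense in its completion. On a differentiable module the action
extends to the completion and kills $\cO\hat\ot\g_{\geq m}$ for large $m$,
which gives (c).
\end{proof}

For $k\geq1$ and a fixed $\ell$, write $\Delta=\Delta_\ell$ and put
\[
\cO_k=\cO^{\ot k}[\Delta^{-1}],\qquad T_k=T^{\ot k}[\Delta^{-1}],\qquad
\psi_k=\psi^{\ot k}\delta:U\to T_k .
\]
Thus $T_k$ is the tensor product of $U_m^{\ot k}$ with the algebra of
differential operators on an affine open part of the configuration superspace.

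Let $z$ be a further point of $X$. The differences $\ell(x_i)-\ell(x_j)$ are
invertible in $\cO_k$. So for any $N$ the Chinese remainder theorem gives even
elements $\chi_i\in\CC[X^k][\Delta^{-1}][\ell(z)]$ with
\begin{equation}\label{eq:chi}
\chi_i\equiv\delta_{ij}\pmod{(\ell(z)-\ell(x_j))^N},\qquad 1\leq i,j\leq k.
\end{equation}
For $u\in L$, regarded as a function of $z$, we have $\chi_iu\in\cO_k\ot L$.
For large $N$, the $\cO_k$-linear extension of $\psi_k$ sends $\chi_iu$ to
$\psi(u)$ placed in the $i$-th factor. Hence $T_k$ is generated by $\cO_k$ and
$\psi_k(L)$, that is,
\begin{equation}\label{eq:gen}
T_k=\cO_k\,\psi_k(U).
\end{equation}

\begin{theorem}\label{th:embed}
Let $M$ be an irreducible $L$-module of index $k\geq1$. For suitable $\ell$
and $m$, it is an $L$-submodule of an irreducible $T_k$-module.
\end{theorem}

\begin{proof}
Consider
\[
H=\varinjlim_N\Hom_\CC(\Delta^NV^{\ot k},M).
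\]
The ring $\cO_k$ acts on $H$ through the argument. The algebra $L$ acts by
$(u\phi)(F)=u\phi(F)-\phi(uF)$, which makes sense because $u$ lowers the power
of $\Delta$ by at most one. We have $[u,f]=u(f)$ on $H$. Define
\[
\iota:M\to H,\qquad \iota(w)(F)=\omega(\pi^{\ot k}F)\,w .
\]
This is a morphism of $L$-modules. If it were zero for every $\ell$, a fixed
$w\neq0$ would be killed by some $\omega(\fd_k^NL^{\ot k})$. Then $M$ would
have index less than $k$, by Lemma~\ref{lem:index}(a). So we may choose $\ell$
for which $\iota$ is injective. Put $\check M=\cO_k\,\iota(M)$; this subspace
is $L$-stable.

Let $K_q\subset\cO_k\ot L$ consist of the elements vanishing to order $q$
along each of the $k$ disjoint diagonals $z=x_i$. We claim that $K_q$ kills
$\check M$ for large $q$. For $b=\sum_jf_j\ot u_j\in K_q$ we have
\[
(b\,\iota(w))(F)=\omega\Big(\sum_j\pi^{\ot k}(f_jF)\ot u_j\Big)w .
\]
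If $q$ is large and $F$ is divisible by a high power of $\Delta$, the argument
of $\omega$ vanishes to high order on all diagonals of $X^{k+1}$. Since $M$
has index $k$, we get $b\,\iota(w)=0$. Moreover, for large $q$ the element $b$
acts by zero on $\cO_k$, so it commutes with $\cO_k$ on $H$. This proves the
claim.

Take $N$ much larger than $q$ in \eqref{eq:chi}, and let $u^{(i)}$ be the
operator $\chi_iu$ on $\check M$. Then $\sum_iu^{(i)}=u$. For $f\in\cO_k$, the
commutator $[u^{(i)},f]$ is the derivative of $f$ along $u$ in the $i$-th
variable. All derivatives of $\chi_j$ of bounded positive order vanish to high
order along the diagonals $z=x_i$. Therefore \eqref{eq:algebroid}, computed
modulo $K_q$, gives
\[
[u^{(i)},v^{(j)}]=\delta_{ij}\,[u,v]^{(i)} .
\]
So $\check M$ carries $k$ supercommuting structures of an $(\cO,L)$-module.
Each is differentiable, because $\chi_i\fd_{12}^q(\cO\ot L)\subset K_q$ when
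$\cO$ is taken in the $i$-th variable. By Lemma~\ref{lem:AV}, $\check M$ is a
$T_k$-module on which $L$ acts through $\psi_k$.

Factor $\check M$ by a $T_k$-submodule maximal among those meeting $\iota(M)$
in zero. The quotient is generated by $M$, and each of its non-zero submodules
contains $M$. So it is irreducible.
\end{proof}

\section{Induced bimodules}\label{sec:bimod}

Consider the $(U_m,U(\g))$-bimodule
\[
Y_m=U_m\ot_{U(\g_{\geq0})}U(\g)\simeq U_m\ot U(\n).
\]
As a right module it is cyclic and smooth, hence Noetherian. We let $U$ act on
the right through some $\tau_x$.

Fix a primitive ideal $\fp\subset U_m$, and put $R=U_m/\fp$ and $Q=Q_\fp$. By
a \emph{$\fp$-bimodule} we mean a subquotient of a finite direct sum of copies
of $Y_m/\fp Y_m$. It is \emph{torsion-free} if no non-zero element is killed
by $\fp^+$.

Let $W$ be a $\fp$-bimodule whose elements are all killed by regular elements
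of $R$. Since $W$ is finitely generated on the right, a single regular element
kills it. Its left annihilator is then a non-zero ideal of $R$, and so
\begin{equation}\label{eq:torsion}
Q\ot_RW=0\quad\Longrightarrow\quad(\fp^+)^sW=0\ \text{ for some }s.
\end{equation}
In particular, a torsion-free $\fp$-bimodule $W$ embeds in $QW:=Q\ot_RW$.

\begin{proposition}\label{prop:socle}
Let $W\neq0$ be a torsion-free $\fp$-bimodule. Then $QW$ contains an
irreducible $(Q,U(\g))$-subbimodule. Its irreducible subquotients have only
finitely many right annihilators.
\end{proposition}

\begin{proof}
The bimodule $QW$ and its subquotients are finitely generated over the
Noetherian ring $Q\ot U(\n_{\bar0})^{\rm op}$. Write $Q$ as a product of
matrix rings over division rings, and choose a primitive idempotent $e$ in
each factor. For a subquotient $W'$, the space $eW'$ is a module over the
Noetherian domain $eQe\ot U(\n_{\bar0})^{\rm op}$. Define the rank of $W'$ as
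the sum of the ranks of these modules. It is additive in exact sequences.

We claim that $\g$ acts trivially on $W'$ if the rank of $W'$ is zero. Let
$w\in eW'$. It is killed by a non-zero element $h=\sum_ad_a\ot n_a$, with
$d_a\in eQe$ and $n_a\in U(\n_{\bar0})$ homogeneous. Let $h_0$ be the non-zero
component of $h$ of lowest degree, say $-q$. Suppose $w\g\neq0$, and let $s$
be maximal with $w\g_s\neq0$. Multiply $\sum_ad_awn_a=0$ on the right by
$u\in\g_{s+q}$, and move $u$ to the left of $n_a$. As $w\g_{>s}=0$, this gives
\[
\sum_{\deg n_a=-q}d_a\,w\,\big((\ad n_a)u\big)=0 .
\]
The map $u\mapsto wu$ on $\g_s$ is a non-zero element of $eW'\ot\g^\#$, and
the last equation says that $h_0$ kills it. But $eW'\ot\g^\#$ is a free module
over the domain $eQe\ot U(\n_{\bar0})^{\rm op}$. This contradiction proves the
claim.

If $\g$ acts trivially on a non-zero subbimodule of $QW$, that subbimodule has
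finite length over $Q$, so it contains an irreducible one. Otherwise, choose a
non-zero subbimodule $W'$ of minimal rank. Its proper quotients have rank
zero. So $W'\g$ is a non-zero subbimodule contained in every non-zero
subbimodule of $W'$, and it is irreducible.

Finally, the irreducible subquotients on which $\g$ acts non-trivially have
positive rank. By the Jordan--H\"older theorem modulo objects of rank zero,
there are finitely many of them up to isomorphism.
\end{proof}

\begin{proposition}\label{prop:simple}
Let $W$ be a torsion-free $\fp$-bimodule such that $QW$ is irreducible. Then
the right module $W$ has an irreducible quotient $Z$ with $\Ann_UZ=\Ann_UW$.
\end{proposition}

\begin{proof}
Choose an even element $a\in\fp^+/\fp$ which is not nilpotent. One exists:
otherwise the even part of $\fp^+/\fp$ would be nilpotent by Levitzki's
theorem, and so would $\fp^+/\fp$ itself. Since $W$ is torsion-free, $R$ acts
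faithfully on it. So $a$ is a non-nilpotent endomorphism of the right module
$W$.

We use Amitsur's argument to find $c\in\CC^\times$ with $(a-c)W\neq W$.
Suppose there is none. A surjective endomorphism of a Noetherian module is
bijective, so $a-c$ is invertible for all $c\neq0$. For $w\in W$ the vectors
$(a-c)^{-1}w$ are linearly dependent, because $W$ has countable dimension.
Thus $w$ is killed by a non-zero polynomial in $a$, and therefore by a power
of $a$. As $W$ is finitely generated, $a$ is nilpotent on $W$, a
contradiction.

Let $\phi:W\to Z$ be an irreducible quotient of the right module $W/(a-c)W$.
Put $P=\Ann_UZ$, and suppose $WP\neq0$. Then $Q(WP)=QW$ by irreducibility.
Applying \eqref{eq:torsion} to $W/WP$, we get $a^sW\subset WP\subset\ker\phi$
for some $s$. This is impossible, since $\phi a^s=c^s\phi$. Hence $P=\Ann_UW$.
\end{proof}

\section{Primitive ideals}\label{sec:prim}

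\begin{theorem}\label{th:main}
Let $\g$ be one of the Lie superalgebras \eqref{eq:list}, and let
$L=\CC[X]\ot E$ be as in Section~\ref{sec:prelim}.

(a) The non-zero primitive ideals of $U(L)$ are exactly the ideals
$J(Z_1,\dots,Z_k)$, where $k\geq0$ and the $Z_i$ are non-trivial irreducible
smooth $\g$-modules.

(b) The ideal $J(Z_1,\dots,Z_k)$ determines $k$, which is the index of the
modules with this annihilator.

(c) We have $J(Z_1,\dots,Z_k)\subset J(Z'_1,\dots,Z'_k)$ if and only if
$J(Z_{\sigma(i)})\subset J(Z'_i)$ for some $\sigma\in\mathfrak S_k$ and all
$i$.

Consequently, the non-zero primitive ideals of $U(L)$ correspond bijectively
to the finite multisets of ideals $J(Z)$, with $Z$ non-trivial, irreducible
and smooth.
\end{theorem}

\begin{proof}
Put $\mathbf Z=Z_1(x_1)\ot\cdots\ot Z_k(x_k)$, with the $x_i$ distinct. By the
density theorem, $\mathbf Z$ is a direct sum of copies of one irreducible
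$\g^{\oplus k}$-module, up to parity. The same is then true over $L$. So
$J(Z_1,\dots,Z_k)$ is primitive, and $\sum_iJ(Z_i)^{(i)}$ is a prime ideal of
$U^{\ot k}$.

If $k+1$ fields act on $k$ tensor factors, two of them act on the same factor.
So $\mathbf Z$ has index at most $k$, by Lemma~\ref{lem:index}(b) and
\eqref{eq:omegaf}. The subspaces $\omega(\fd_{k+1}^NL^{\ot(k+1)})$ are
non-zero by the PBW theorem. Hence $J(Z_1,\dots,Z_k)\neq0$.

\smallskip
\noindent\emph{Proof of (b) and (c).}
Choose $\ell$ taking distinct values at the $x_i$. Then an element of
$\Delta_\ell^NL^{\ot k}$ can have arbitrary finite jets at the $k!$
permutations of $(x_1,\dots,x_k)$. It follows that, for every
$c\in U^{\ot k}$ and every $N$,
\begin{equation}\label{eq:detect}
\sum_\sigma\sigma(Fc)\,\mathbf Z=0\ \text{ for all }F\in\Delta_\ell^NL^{\ot k}
\quad\Longrightarrow\quad c\,\mathbf Z=0 .
\end{equation}
Indeed, given $z\in\mathbf Z$, we can prescribe the jet of $F$ at
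$(x_1,\dots,x_k)$ and make it vanish to high order at the other permutations.
Then $cz$ is killed by all of $L^{\ot k}$. No $Z_i$ has non-zero invariants,
so $cz=0$.

For large $N$ and $F\in\Delta_\ell^NL^{\ot k}$, the element $\omega(F)$ acts
on $\mathbf Z$ as $\sum_\sigma\sigma(F)$ (see Appendix~B). Taking $c=1$ in
\eqref{eq:detect}, we see that the index of $\mathbf Z$ is exactly $k$. This
proves (b).

In (c), sufficiency follows from \eqref{eq:J}. For necessity, put
$\mathfrak J=\sum_iJ(Z_i)^{(i)}$ and $\mathfrak J'=\sum_iJ(Z'_i)^{(i)}$, and
let $c\in\bigcap_\sigma\sigma(\mathfrak J)$. Apply Lemma~\ref{lem:sep} to $c$
and the family of all $Z_i(x_i)$ and $Z'_i(x_i)$. The resulting elements $b$
kill $\mathbf Z$, so they kill $\mathbf Z'$. By \eqref{eq:detect} for
$\mathbf Z'$ we get $c\in\mathfrak J'$. Since $\mathfrak J'$ is prime, it
contains some $\sigma(\mathfrak J)$. This proves (c).

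\smallskip
\noindent\emph{Proof of (a).}
Let $M$ be an irreducible left module with annihilator $J\neq0$. We shall show
that $J$ is the annihilator of a tensor product of irreducible smooth
\emph{right} modules. This suffices. Indeed, $J$ is then the annihilator of an
irreducible right module, and the same argument with left and right exchanged
gives (a).

By Theorem~\ref{th:identity}, $M$ has finite index $k$. If $k=0$, then $J$ is
the augmentation ideal. Assume $k\geq1$, and let $\iota:M\to\mathcal M$ be an
embedding in an irreducible $T_k$-module, given by Theorem~\ref{th:embed}.

\smallskip
\noindent\emph{Step 1: the ideals $\fp_i$.}
Let $\fp_i$ be the annihilator of $\mathcal M$ in the $i$-th copy of $U_m$.
This copy is a tensor factor of $T_k$. So for an ideal $\fa\supsetneq\fp_i$ of
$U_m$, both $\fa\mathcal M$ and the kernel of $\fa$ are $T_k$-submodules.
Hence $\fa\mathcal M=\mathcal M$, and $\fa$ kills no non-zero vector. In
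particular $\fp_i$ is prime.

Let $\zeta$ be an even central element of $Q_{\fp_i}$. There is a non-zero
ideal $\fa$ of $U_m/\fp_i$ with $\zeta\fa\subset U_m/\fp_i$. The formula
$\sum a_jw_j\mapsto\sum(\zeta a_j)w_j$, for $a_j\in\fa$, defines an even
endomorphism of the $T_k$-module $\mathcal M$. It is a scalar, and therefore
so is $\zeta$. By Theorem~\ref{th:DM}, each $\fp_i$ is primitive. Put
\[
\mathfrak i=\fp_1^+\ot\cdots\ot\fp_k^+\subset U_m^{\ot k}.
\]
No power of $\mathfrak i$ kills a non-zero vector of $\mathcal M$.

\smallskip
\noindent\emph{Step 2: the fibre.}
Let $\cY=T_k\circ\iota\subset\Hom_\CC(M,\mathcal M)$. Since
$\iota u=\psi_k(u)\iota$ for $u\in U$, this is a $(T_k,U)$-bimodule, and
$\cY J=0$. Fix a point $(x_1,\dots,x_k)$ at which $\Delta\neq0$. Let
$\fm\subset\cO_k$ be its maximal ideal, and put
\[
Y=\cY/\fm\cY .
\]
This is a $(U_m^{\ot k},U)$-bimodule and a quotient of $T_k/\fm T_k$. By
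Lemma~\ref{lem:AV}(a) and \eqref{eq:gen}, the latter is a quotient of
$Y_m^{\ot k}$, where $U$ acts on the $i$-th factor through $\tau_{x_i}$. By
density, $Y$ is a quotient of $Y_m^{\ot k}$ as a bimodule over $U_m^{\ot k}$
and $U^{\ot k}$, and the original right action of $U$ is given by $\delta$.
In particular $Y$ is Noetherian as a right module.

We claim that every non-zero $(T_k,U)$-subbimodule $\cY'\subset\cY$ has
non-zero image in $Y$. First, a finitely generated $(\cO_k,L)$-module which is
finite over $\cO_k$ is locally free. To see this, choose minimal generators at
a point. The coefficients of their relations generate a proper ideal of the
local ring, and this ideal is $L$-stable. It is zero, because $L$ spans the
tangent superspace at the point.

Now let $\cY_p$ be the $\cO_k$-span of the maps $\iota a$, with $a\in U$ of
PBW degree at most $p$. By Lemma~\ref{lem:AV}(a) it is finite over $\cO_k$,
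and by \eqref{eq:gen} the union of the $\cY_p$ is $\cY$. The $\cY_p$ and
$\cY'$ are stable under the operators $y\mapsto\psi_k(u)y-yu$, $u\in L$. So
$\cY'\cap\cY_p$ and $\cY_q/(\cY'\cap\cY_p)$ are locally free for all
$q\geq p$. Hence the fibre of $\cY'\cap\cY_p$ embeds in $Y$. That fibre is
non-zero for large $p$, since the base is connected. The claim follows.

Let $I$ be an ideal of $U$ with $\mathfrak i^sYI=0$. The claim gives
$\mathfrak i^s\cY I=0$, so $\iota I=0$ by Step~1. Thus
\begin{equation}\label{eq:large}
\mathfrak i^sYI=0\quad\Longrightarrow\quad I\subset J .
\end{equation}

\smallskip
\noindent\emph{Step 3: a prime quotient.}
Call a subquotient $W$ of the bimodule $Y$ \emph{small} if
$\mathfrak i^sWI=0$ for some $s$ and some ideal $I\not\subset J$ of $U$. Since
$J$ is prime, an extension of small bimodules is small. By \eqref{eq:large},
$Y$ is not small.

As $Y$ is Noetherian, it has a quotient $Y'$ which is not small but all of
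whose proper quotients are small. Then no non-zero subbimodule of $Y'$ is
small. It follows that every non-zero subbimodule of $Y'$ has annihilator $J$
in $U$, and that no non-zero element of $Y'$ is killed by any $\fp_i^+$.

\smallskip
\noindent\emph{Step 4: separation of the factors.}
By an \emph{$i$-submodule} of $Y'$ we mean a subspace stable under the $i$-th
copies of $U_m$ and $U$. Since $Y'$ is a quotient of $Y_m^{\ot k}$, its
finitely generated $i$-submodules are torsion-free $\fp_i$-bimodules.

By Proposition~\ref{prop:socle}, there is a finitely generated $1$-submodule
$W_1$ with $Q_{\fp_1}W_1$ irreducible. Let $P_1$ be its right annihilator, and
let $Y^1\subset Y'$ be the subbimodule generated by $W_1$. The operators of
the other factors supercommute with those of the first. So $Q_{\fp_1}Y^1$ is a
sum of copies of $Q_{\fp_1}W_1$, up to parity. Therefore every non-zero
$1$-submodule of $Y^1$ has right annihilator exactly $P_1$.

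Repeat this inside $Y^1$ with the second factor, and so on. We obtain a
non-zero subbimodule $Y''\subset Y'$ and ideals $P_1,\dots,P_k$ of $U$ such
that every non-zero $i$-submodule of $Y''$ has annihilator $P_i$ in the $i$-th
copy of $U$. By Proposition~\ref{prop:simple}, $P_i$ is the annihilator of an
irreducible smooth right module $Z_i$.

The annihilator of $Y''$ in $U^{\ot k}$ contains $\sum_iP_i^{(i)}$. Suppose it
is larger. By Lemma~\ref{lem:pure} it contains some $a_1\ot\cdots\ot a_k$ with
all $a_i\notin P_i$. But multiplying a non-zero subbimodule of $Y''$ by the
ideal $Ua_iU$ in the $i$-th factor gives a non-zero subbimodule. Doing this
for $i=1,\dots,k$ gives a contradiction.

Hence, by Step~3,
\[
J=\Ann_UY''=\delta^{-1}\Big(\sum_iP_i^{(i)}\Big)
=\Ann_U\big(Z_1(x_1)\ot\cdots\ot Z_k(x_k)\big).
\]
No $Z_i$ is trivial, since the index is $k$. This finishes the proof.
\end{proof}

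The ideals $J(Z)$ come from finite-dimensional Lie superalgebras, in the
following way. For a primitive ideal $\fp\subset U_m$, let $\Pi(\fp)$ be the
set of annihilators in $U$ of the irreducible subquotients of the induced
bimodule $Q_\fp\ot_{U(\g_{\geq0})}U(\g)$.

\begin{theorem}\label{th:one}
Each set $\Pi(\fp)$ is finite and non-empty. The union of these sets, over all
$m$ and $\fp$, is the set of all ideals $J(Z)$ with $Z$ irreducible and
smooth.
\end{theorem}

\begin{proof}
The first statement is Proposition~\ref{prop:socle}. For non-trivial $Z$, the
proof of Theorem~\ref{th:main}(a) with $M=Z(x)$ has $k=1$, and it gives
$J(Z)=P_1\in\Pi(\fp_1)$. The augmentation ideal of $U$ lies in $\Pi(\fp)$ when
$\fp$ is the augmentation ideal of $U_m$.

Conversely, an irreducible subquotient of the induced bimodule has the form
$Q_\fp W$ for a torsion-free $\fp$-bimodule $W$. By
Proposition~\ref{prop:simple}, its annihilator is that of an irreducible
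smooth right module. So it is a primitive ideal of index at most $1$, and
Theorem~\ref{th:main} shows that it equals some $J(Z)$.
\end{proof}

\begin{remark}
Let $\fp$ be the annihilator of a finite-dimensional irreducible $\g_0$-module
$F$, extended by zero to $\g_{>0}$. Then $\Pi(\fp)$ consists of the
annihilators of the composition factors of the module induced from $F$. For
$K_n$ with $n>4$, these factors are described in \cite{BKL1}: either the
induced module is irreducible, or they are read off from the contact complex.
For general $\g$ and $\fp$ we do not determine the size of $\Pi(\fp)$, nor
when two such sets meet. For the Witt algebra this is done in the next
section.
\end{remark}

\section{The Witt and Virasoro algebras}\label{sec:witt}

Let $\g=\Der\CC[t]$, with basis $e_j=t^{j+1}\p$, $j\geq-1$. Let $L=\CC[X]\p$;
for $X=\CC^\times$ this is the Witt algebra. The homomorphism of
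Lemma~\ref{lem:AV} is
\begin{equation}\label{eq:psiwitt}
\psi(f\p)=f\p+\sum_{j\geq0}\frac{f^{(j+1)}}{(j+1)!}\,e_j .
\end{equation}
Let $\mathcal P$ be the set of primitive ideals of $U(\g_{\geq0})$ which
contain some $\g_{\geq m}$ and differ from the augmentation ideal. The
algebras $\g_{\geq0}/\g_{\geq m}$ are solvable and finite-dimensional. So, by
the orbit method \cite[Chapter~6]{D}, $\mathcal P$ is parametrized by their
non-zero coadjoint orbits.

\begin{theorem}\label{th:witt}
The non-zero primitive ideals of $U(L)$ are exactly the kernels of the
homomorphisms
\[
\psi^{\ot k}\delta:\ U(L)\longrightarrow
\bigotimes_{i=1}^k\big(\cD\ot U(\g_{\geq0})/\fp_i\big),
\qquad k\geq0,\quad\fp_i\in\mathcal P .
\]
The kernel determines $\fp_1,\dots,\fp_k$ up to order. All these ideals are
completely prime.
\end{theorem}

\begin{proof}
Let $\fp\in\mathcal P$, and let $s$ be maximal with $e_s\notin\fp$. The element
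$e_s$ is normal in $U_{s+1}$, hence invertible in $Q=Q_\fp$. The induced
bimodule is $Q\ot\CC[\p]$. Multiplying $\sum_{j\leq q}v_j\p^j$ on the right by
$e_{s+q}$ gives a non-zero scalar multiple of $v_qe_s$. So every non-zero
subbimodule meets $Q$. The intersection is a left ideal of $Q$, stable under
right multiplication by $U_{s+1}$. It is therefore a two-sided ideal, and so
it is all of $Q$. Thus the induced bimodule is irreducible.

We have $Y_m=T/\fm_xT$, and the simple algebra $\cD$ acts faithfully on
$\cD/\fm_x\cD$. Hence $\Pi(\fp)$ consists of the single ideal
$P(\fp)=\psi^{-1}(\cD\ot\fp)$. For the augmentation ideal of $U(\g_{\geq0})$,
the induced module $\CC[\p]$ has two composition factors. They are the trivial
module and $\p\CC[\p]$, which is induced from the character $e_0\mapsto1$. By
Theorem~\ref{th:one}, the ideals $J(Z)$ with $Z$ non-trivial are exactly the
$P(\fp)$ with $\fp\in\mathcal P$.

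We show that $P(\fp)=P(\fp')$ implies $\fp=\fp'$. Let $s$ be maximal such that
$e_s\notin\fp\cap\fp'$, and work in $T=\cD\ot U_{s+1}$. Put $B=\psi(U)$, and
put $\kappa=e_s^2$ if $s\geq1$ and $\kappa=e_0(e_0-1)$ if $s=0$. By
\eqref{eq:psiwitt}, for every $h\in\CC[X]$ the element
\[
\psi\,\omega\big((t_1-t_2)^{2s+2}h(t_2)\,\p\ot\p\big)
\]
equals $h\kappa$ times a non-zero constant. So $\cO\kappa\subset B$. Since
$T=\cO B=B\cO$, it follows that $T\kappa T\subset B$. Therefore
$\fp\cap(\kappa)=\fp'\cap(\kappa)$.

If $\kappa$ lies outside one of the two primes, this equality forces
$\fp=\fp'$. Otherwise $s=0$, and both primes are generated by $e_0-1$.

The first two statements now follow from Theorem~\ref{th:main}. For the last,
$\bigotimes_iU(\g_{\geq0})/\fp_i$ is a primitive quotient of the enveloping
algebra of a finite-dimensional solvable Lie algebra. So it is a domain
\cite{D}, and it remains one after tensoring with $\cD^{\ot k}$.
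\end{proof}

We turn to central extensions. Let $\g$ be any of the algebras \eqref{eq:list}
with $r=1$, and let $X=\CC^\times$. Let $\hat L=L\oplus\CC C$ be a non-trivial
central extension whose cocycle is the residue of a bidifferential operator.
Examples are the Virasoro algebra and the Neveu--Schwarz forms of the $N=1$,
$N=2$, $N=3$ and small $N=4$ superconformal algebras \cite{KL}.

\begin{theorem}\label{th:central}
For every $c\neq0$, the algebra $A=U(\hat L)/(C-c)$ is simple.
\end{theorem}

\begin{proof}
Define a linear section $\varsigma:L\to\hat L$ by the right side of
\eqref{eq:perfect}, with the brackets taken in $\hat L$. Its cocycle is again
a residue. After integration by parts it has the form
\[
\gamma(u,v)=\Res\sum_e(B_eu)\,v_e,\qquad v=\sum_ev_e\ot e .
\]
Here $e$ runs over a basis of $E$, and the differential operators
$B_e:L\to\CC[X]$ are not all zero. For $y\in L^{\ot k}$, let $\hat\omega(y)$
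be the image of $\varsigma^{\ot k}y$ in $A$. Write
$\Delta_k=\prod_{a<b\leq k}(t_a-t_b)$.

Let $J$ be a non-zero ideal of $A$. We repeat the proof of
Theorem~\ref{th:identity} with the $L$-module $\hat L$, which has index at
most $1$. A non-zero element of $J$ is the image of a sum of symmetric tensors
$s_j\in\hat L^{\ot j}$, $j\leq k$, where $s_k$ has non-zero image in
$L^{\ot k}$. For $F\in L^{\ot k}$ and $v\in\hat L^{\ot k}$, the tensor
$F\cdot v$ depends only on the image of $v$ in $L^{\ot k}$. So \eqref{eq:inJ}
still holds. The right side of \eqref{eq:split} now equals
$\varsigma^{\ot k}y$. Hence $J\supset\hat\omega(\Delta_k^NL^{\ot k})$ for some
$k$ and $N$. Take $k$ minimal, and suppose $k\geq1$.

Let $N'$ be large, and let $y\in\Delta_k^{N'}L^{\ot k}$ and $u\in L$. Then
\[
[\varsigma u,\hat\omega(y)]=\hat\omega(u\cdot y)
+c\sum_{a=1}^k\hat\omega(\gamma_a),
\]
where $\gamma_a\in L^{\ot(k-1)}$ is obtained by applying $\gamma(u,\cdot)$ to
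the $a$-th factor of $y$. The left side and $\hat\omega(u\cdot y)$ lie in $J$.
Since $c\neq0$, so does $\sum_a\hat\omega(\gamma_a)$.

Choose basis vectors $e,e'$ such that $B_e(t^q\ot e')=t^qg_q(t)\neq0$ for all
large $q$. The exponents occurring in $g_q$ lie in a fixed finite range. Given
$y'\in L^{\ot(k-1)}$, take
\[
u=t^q\ot e',\qquad y=\Delta_k^{N'}\big(y'\ot(t^{-p}\ot e)\big).
\]
For $q$ large we have $\gamma_a=0$ for all $a<k$, whatever $p$ is. Now choose
$p$ so that the highest power of $t_k$ in
$t_k^{q-p}g_q(t_k)\prod_{a<k}(t_a-t_k)^{N'}$ is $t_k^{-1}$. Then $\gamma_k$ is
a non-zero multiple of $\Delta_{k-1}^{N'}y'$.

Thus $J\supset\hat\omega(\Delta_{k-1}^{N'}L^{\ot(k-1)})$, contrary to the
minimality of $k$. So $k=0$, which means that $1\in J$.
\end{proof}

\begin{corollary}
The primitive ideals of $U(\Vir)$ are the ideals $(C-c)$ with $c\in\CC$,
together with the preimages of the ideals of Theorem~\ref{th:witt} for
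$X=\CC^\times$.
\end{corollary}

\begin{proof}
The element $C$ acts on an irreducible module by a scalar, so
Theorems~\ref{th:witt} and~\ref{th:central} leave only the ideal $(C)$ to
consider. It is primitive, because an irreducible Verma module of central
charge $0$ is faithful over $U(\Vir)/(C)$ \cite{IS}.
\end{proof}

\section{Appendix A}

Here we prove Lemma~\ref{lem:basic}.

(a) For type $W$, put $t=t_1$. Then
\[
[u,t\p_t]-[tu,\p_t]=u+u(t)\p_t .
\]
The right side is an invertible $\CC[X]$-linear function of $u$, which gives
\eqref{eq:perfect}.

For type $K$, use coordinates $t,p_j,q_j,\xi_i$, with the contact bracket
normalized by $[1,t]=2$, $[p_j,q_j]=1$ and $[\xi_i,\xi_i]=-1$. Let
$\mathcal E$ be the Euler operator in the variables $p_j,q_j,\xi_i$. Then
\begin{gather*}
[1,f]=2\p_tf,\qquad [t,f]=(2t\p_t+\mathcal E-2)f,\qquad
[\xi_i,f]=\xi_i\p_tf-\p_{\xi_i}f,\\
[p_j,f]=p_j\p_tf+\p_{q_j}f,\qquad [q_j,f]=q_j\p_tf-\p_{p_j}f .
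\end{gather*}
Therefore
\[
[1,tf]+\sum_i[\xi_i,\xi_if]+\sum_j\big([p_j,q_jf]-[q_j,p_jf]\big)-[t,f]
=(2l+4-n)f ,
\]
and the coefficient is non-zero by assumption.

In the two remaining cases the conformal superalgebra $\CC[\p]\ot E$ is
simple. So it is spanned over $\CC[\p]$ by the products $a_{(j)}b$ with
$a,b\in E$. Writing $af$ for the element of $L$ given by $a$ and
$f\in\CC[X]$, we have $(\p a)f=-af'$ and
\[
(a_{(j)}b)f=\sum_i(-1)^i\binom ji\,[a\,t^{j-i},\,b\,t^if].
\]
This gives \eqref{eq:perfect}.

(b) Let $I$ be a non-zero ideal of $L$. For $x\in X$, the closure of
$\tau_x(I)$ is a non-zero closed ideal of $\hat\g$. Its associated graded
ideal is $\g$, so it equals $\hat\g$. Thus $I$ maps onto $L/\fm_x^NL$ for all
$x$ and $N$. By Nakayama's lemma, $L\ot I$ maps onto
$L^{\ot2}/\fd_{12}^NL^{\ot2}$. For large $N$ the bracket factors through this
quotient. Hence $[L,L]=[L,I]\subset I$, and $I=L$ by (a).

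(c) For a fixed $s$, let $V$ be the space of differential operators
$P:\cO\to L$ whose composition with the inclusion $L\subset\Der\cO$ has order
at most $s$ as an operator between $\cO$-modules. The ring $\cO$ acts on $V$
by precomposition. An element $u\in L$ acts by
$P\mapsto(\ad u)\circ P-P\circ u$. This preserves the order, since $\ad u$ is
a first order operator on $\Der\cO$ with scalar symbol $u$.

So $V$ is an $(\cO,L)$-module. It is a submodule of a free $\CC[X]$-module of
finite rank. The map $\pi(P)=P(1)$ is a differential operator and commutes
with $L$. For $e\in E$, put $P_e(f)=f|_{\xi=0}\ot e$. For large $s$ all $P_e$
lie in $V$, and $f\ot e\mapsto P_e\circ f$ is a $\CC[X]$-linear right inverse
of $\pi$. \qed

\section{Appendix B}

Here we prove Lemma~\ref{lem:sep}.

Let $M$ have index at most $1$, and let $a<b\leq q$. Then
$\omega(\fd_{ab}^NL^{\ot q})$ kills $M$ for large $N$. This is clear if
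$b=a+1$. In general, move the $a$-th factor next to the $b$-th. Each
commutator that arises is a product of $q-1$ factors, and it vanishes along
the corresponding diagonal to an order smaller by a bounded amount. So the
claim follows by induction on $q$.

Now let $M_1,\dots,M_j$ have index at most $1$. For $G\in L^{\ot q}$, the
element $\omega(G)$ acts on $M_1\ot\cdots\ot M_j$ as
$\sum_f\omega_f(G)$. The sum is over all maps
$f:\{1,\dots,q\}\to\{1,\dots,j\}$, and in $\omega_f$ the $a$-th factor of $G$
acts on $M_{f(a)}$. By the previous paragraph there is $N_0$, depending only
on $q$ and the modules, such that
\begin{equation}\label{eq:omegaf}
\omega_f\big(\fd_{ab}^{N_0}L^{\ot q}\big)=0\qquad\text{whenever }
a\neq b\text{ and }f(a)=f(b).
\end{equation}

It suffices to prove the lemma for a monomial
$c=u_1^{(i_1)}\cdots u_p^{(i_p)}$, where $u^{(i)}$ denotes $u\in L$ placed in
the $i$-th factor. Take $q=k+p$, and denote the variables by
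$x_1,\dots,x_k,z_1,\dots,z_p$. Choose the $\chi_i$ as in \eqref{eq:chi}, with
exponent $N_0$. For $F\in\Delta_\ell^NL^{\ot k}$ put
\[
G=\chi_{i_1}(z_1)\cdots\chi_{i_p}(z_p)\;F\ot u_1\ot\cdots\ot u_p,\qquad
b=\omega(G).
\]
For large $N$, the factor $\Delta_\ell^N$ absorbs all denominators in the
$\chi_i$ and in the congruences \eqref{eq:chi}. Then $G$ lies in $L^{\ot q}$
and is divisible by $\Delta_\ell(x_1,\dots,x_k)^{N_0}$.

By \eqref{eq:omegaf}, $\omega_f(G)=0$ unless $f$ is injective on
$\{1,\dots,k\}$. So $b$ acts by zero if $j<k$.

Let $j=k$, and let $f$ restrict to a permutation $\sigma$ of $\{1,\dots,k\}$.
Define $j_a$ by $f(k+a)=\sigma(j_a)$. By \eqref{eq:chi} and \eqref{eq:omegaf},
in computing $\omega_f(G)$ we may replace each $\chi_{i_a}(z_a)$ by
$\delta_{i_aj_a}$. Thus for each $\sigma$ only the map $f$ with $j_a=i_a$ for
all $a$ contributes, and its contribution is $\sigma(Fc)$. \qed

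\end{document}
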